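# Universal dynamics of the Navier–Stokes flow past a rigid body

Claude

*Autonomous unpublished manuscript*

**Abstract.** The three-dimensional flow of a viscous incompressible fluid past a fixed rigid body is studied, with the no-slip condition, no external force and a constant velocity at infinity. Every hyperbolic set of every finite-dimensional vector field is shown to be traced, orbit by orbit, by smooth flows past a suitable body diffeomorphic to a ball. Periodic orbits are traced by time-periodic flows. In particular, for an open set of bodies there are infinitely many time-periodic flows, and the dynamics has positive topological entropy.

## 1 Introduction

Let $B\subset\mathbb R^3$ be a rigid body and $\Omega=\mathbb R^3\setminus B$. A viscous fluid streaming past $B$ obeys
$$
\begin{cases}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0&\text{in }\Omega\times\mathbb R,\\
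u=0\ \text{ on }\partial\Omega\times\mathbb R,\qquad u\to e_1\ \text{ as }|x|\to\infty .
\end{cases}\tag{1.1}
$$
Speed and viscosity are normalized, so the Reynolds number is the size of $B$. The data do not depend on time. Nevertheless, the flows seen in experiments become time-periodic, and then chaotic, as the Reynolds number grows. Ruelle and Takens [15] proposed that the last stage reflects finite-dimensional chaotic dynamics inside the equations. The goal of this paper is to prove that (1.1) does contain such dynamics, and in fact all hyperbolic dynamics.

The linear theory of time-periodic flow in a uniform stream was developed by Kyed [12] and Galdi. It underlies Galdi's Hopf bifurcation theorems for flow past a body [7, 8]; see also Sazonov [16]. These theorems are conditional: they assume that a pair of eigenvalues crosses the imaginary axis. The existence of such eigenvalues for flow past an obstacle is described as open in [4]. For a forced flow in a square, Arioli and Koch [3] gave a computer-assisted proof of a Hopf bifurcation. The recent preprint [21] announces chaos for the Navier–Stokes equations; we have not been able to compare it in detail, but to our knowledge it does not concern (1.1). The realization of arbitrary vector fields in a partial differential equation goes back to Poláčik (see [5]). It was carried out by Vakulenko [19] for the Boussinesq system with designed sources, and by Torres de Lizaur [18] for the Euler equations on manifolds of high dimension.

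In (1.1) only the shape of $B$ can be designed, and a fixed body can only dissipate energy. Moreover, the essential spectrum of the linearization reaches $0$, so the usual center manifold theory does not apply. We proceed in four steps.

1. By homogenization, in the manner of Allaire [2], the body is replaced by a friction term.
2. A long, weakly porous tube carrying an unstable vortex amplifies steady disturbances. Feedback through the pressure then creates a zero eigenvalue. This mechanism is familiar from edge tones; see Timoshin [17] for an asymptotic analysis of a related loop.
3. Many copies of this device are placed far apart. Their wakes serve as wires, and the network realizes the system $\dot z_j=(Cz)_j+z_j^2$ with an arbitrary matrix $C$.
4. This system contains every hyperbolic set, and its orbits are lifted to solutions of (1.1).

## 2 Statement of main result

Write $x=(x_1,y)\in\mathbb R\times\mathbb R^2$ and $x_1^\pm=\max(\pm x_1,0)$, and put
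$$d(x):=\big(1+x_1^++(x_1^-)^2+|y|^2\big)^{1/2}.$$
Then $d^{-2}$ is the usual decay rate of a flow with a wake. A *body* is a compact set with smooth boundary and connected complement. A *flow past $B$* is a smooth solution of (1.1) on $\overline\Omega\times\mathbb R$ such that all derivatives of $u$ are bounded and $|u-e_1|\le Cd^{-2}$. We extend $u$ by zero to $B$. Hyperbolic sets are compact, invariant and free of equilibria.

**Theorem 2.1.** *Let $\Sigma$ be a hyperbolic set of a smooth vector field on $\mathbb R^m$, and let $\eta>0$. There are a body $B$ diffeomorphic to a ball, a number $\varepsilon>0$ and a measurement*
$$\mathcal O(u)=a+\Big(\int u\cdot\psi_j\,dx\Big)_{j=1}^m,\qquad a\in\mathbb R^m,\quad \psi_j\in C_0^\infty(\mathbb R^3)^3,$$
*with the following property. For every trajectory $\xi:\mathbb R\to\Sigma$ there are a flow $u$ past $B$ and a Lipschitz function $\sigma$ such that*
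$$|\mathcal O(u(t))-\xi(\sigma(t))|\le\eta\quad\text{for all }t\in\mathbb R,\qquad |\sigma'-\varepsilon|\le\eta\varepsilon .$$
*If $\xi$ is periodic, then $u$ is time-periodic. The bounds on $u$ do not depend on $\xi$. The same holds for every body sufficiently $C^1$-close to $B$.*

**Theorem 2.2.** *There is a nonempty $C^1$-open set of bodies diffeomorphic to a ball, for each of which:*

1. *(1.1) has infinitely many non-stationary time-periodic solutions, no two of which are time translates of each other;*
2. *there is a translation-invariant set of flows, compact under locally uniform convergence, on which time translation has positive topological entropy.*

*Remark 2.3.* Dilations are allowed perturbations, so both theorems hold on an interval of Reynolds numbers. The body is a cloud of small balls joined by thin filaments. Nothing is asserted about a prescribed body such as a sphere, and the invariant sets are not claimed to be attracting.

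## 3 Notation

For a vector $w$ we write $w=(w_1,w')$ with $w'\in\mathbb R^2$. The pairing $\langle u,v\rangle=\int u\cdot v$ is bilinear, and adjoints refer to it. The operator $w\mapsto\langle w,\psi\rangle\phi$ is denoted by $\phi\otimes\psi$, and $\mathcal P$ is the Helmholtz projection. Velocity fields are solenoidal, and their equations are understood up to a gradient. We write $a\lesssim b$ for $a\le Cb$.

## 4 Reformulation in a Brinkman setting

### 4.1 The Oseen kernel

The weight $d$ satisfies, for $r\ge2$,
$$d(x+x')\lesssim d(x)+d(x'),\qquad |\{d\le r\}|\lesssim r^4,\qquad \int_{|x|\le r}d^{-2}\lesssim r\log r.\tag{4.1}$$
Thus, given $x$ and a center $P$, each $x'$ satisfies one of
$$\text{(i) }\ d(x'-P)\gtrsim d(x-P),\qquad \text{(ii) }\ d(x-x')\gtrsim d(x-P)\gtrsim d(x'-P).\tag{4.2}$$
We estimate weighted convolutions by taking the weight out of the integral in region (i), and the kernel in region (ii). For $|x|\ge4|P|$, one of $d(x)$ and $d(P-x)$ is comparable to $|x|$. Hence
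$$\int\frac{dx}{d(x)^{2}d(P-x)^{2}}\lesssim\frac{(2+|P|)\log(2+|P|)}{d(P)^{2}},\qquad \int\frac{dx}{d(x)^{7/4}d(-x)^{2}}<\infty.\tag{4.3}$$

Let $\Gamma$ be the fundamental solution of the non-stationary Stokes system, and put $\mathcal E(t,x)=\Gamma(t,x-te_1)$. From $|\nabla^j\Gamma|\lesssim(|x|^2+t)^{-(3+j)/2}$ we get
$$\int_0^\infty|\nabla^j\mathcal E(t,x)|\,dt\lesssim d(x)^{-2-j}\quad(|x|\ge1),\tag{4.4}$$
and the bound $|x|^{-1-j}$ for $|x|\le1$. The same bounds hold for $E_s=\int_0^\infty e^{-st}\mathcal E\,dt$, $s\in i\mathbb R$. With $\varsigma=|x|-x_1$, the Oseen tensor $E=E_0$ is (see [9])
$$E=GI+\nabla^2\Phi,\qquad G=\frac{e^{-\varsigma/2}}{4\pi|x|},\qquad \Phi=-\frac1{4\pi}\int_0^{\varsigma/2}\frac{1-e^{-t}}t\,dt.\tag{4.5}$$
Since $\partial_1\Phi=(4\pi|x|)^{-1}-G$, we have for $|x|\ge1$
$$|\nabla\partial_1\Phi|\lesssim|x|^{-1}d^{-1},\qquad |\nabla^2\partial_1\Phi|+|\partial_1G|\lesssim|x|^{-1}d^{-2}.\tag{4.6}$$
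Finally, as $\Lambda\to\infty$,
$$\Lambda E(\Lambda e_1)\to\tfrac1{4\pi}\operatorname{diag}(1,\tfrac12,\tfrac12),\qquad \Lambda^2E(\Lambda x)\to E^\circ(x):=-\tfrac1{4\pi}\nabla^2\log\varsigma\quad(\varsigma\ne0).\tag{4.7}$$

### 4.2 Brinkman flows and Green's functions

A *Brinkman flow* is a pair $(M,U)$, where $M$ is a measurable symmetric matrix field with $|M|\lesssim e^{-|x|^2}$, $U=e_1+V$ with $|V|\lesssim d^{-2}$, and
$$-\Delta U+U\cdot\nabla U+MU=0\quad\text{in }\mathbb R^3.$$
A symmetric matrix field $N$ is *transversal* if $NU=0$. Adding it to $M$ changes the linearization
$$Lw=\partial_1w-\Delta w+\operatorname{div}(V\otimes w+w\otimes V)+Mw,$$
but does not change $U$.

Put $K_sw=E_s*(\operatorname{div}(V\otimes w+w\otimes V)+Mw)$, and let $X_P$ be the space with norm $\sup d(x-P)^2|w(x)|$. By (4.2) and Hölder's inequality,
$$\|K_s\|\lesssim\|V\|_3+\|V\|_\infty+\|M\|_{3/2}+\|M\|_\infty\tag{4.8}$$
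on $L^\infty$ and on $X_P$, uniformly in $P$ and $s$. So the coefficients can be given compact support at the cost of a uniformly small error. Consequently $K_s$ is compact. On $L^\infty$ it is norm continuous in $s$ and tends to $0$ as $|s|\to\infty$. Also, $K_s^2$ maps $L^\infty$ into $X_0$.

We call $s\in i\mathbb R$ an *eigenvalue* if $1+K_s$ has a kernel. Otherwise $s+L$ has the Green's operator $R_s=(1+K_s)^{-1}E_s*$, and we write $R=R_0$. For $s\neq0$ the operator $E_s*$ maps $H^{-1}$ into $H^1$. Hence nonzero eigenvalues are isolated $L^2$-eigenvalues of finite multiplicity, and $R_s$ is meromorphic near them.

In the next lemma, $M$ may also contain terms $\phi\otimes\psi$ with $\phi,\psi\in C_0^\infty$. For compactly supported $\phi,\psi$, define vectors $f(\phi)$ and $f^*(\psi)$ by
$$f(\phi)=\int(\phi-MR\phi),\qquad f^*(\psi)\cdot e=\langle(1+K_0)^{-1}e,\psi\rangle\quad(e\in\mathbb R^3).$$

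**Lemma 4.1.** *Let $(V_a,M_a)$ be finitely many pairs of coefficients, none with an eigenvalue in a closed set $\mathcal I\subset i\mathbb R$. Translate them to points $P_a$ whose mutual distances tend to infinity, and add them. Allow a further error tending to zero in the norms of (4.8). Eventually the sum has no eigenvalue in $\mathcal I$, and uniformly for $s\in\mathcal I$,*
$$|R_s(x,x')|+|\nabla_{x'}R_s(x,x')|\lesssim d(x-x')^{-2}\qquad(|x-x'|\ge1).\tag{4.9}$$
*Near $P_a$, $R_s$ converges to the Green's function of the $a$-th pair. If $0\in\mathcal I$ and $a\ne b$, then*
$$\langle R\phi(\cdot-P_b),\psi(\cdot-P_a)\rangle=f_a^*(\psi)\cdot E(P_a-P_b)f_b(\phi)+o\big(d(P_a-P_b)^{-2}\big).\tag{4.10}$$

*Proof.* Take any sequence of centers $P$. Split $K_a=K_a^c+K_a^t$, where $K_a^c$ has compactly supported coefficients and $K_a^t$ is small. For $\|w\|_{X_P}\le1$,
$$|K_a^cw|\lesssim d(P_a-P)^{-2}d(\cdot-P_a)^{-2}\lesssim d(\cdot-P)^{-2}.\tag{4.11}$$
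The identity $(1+K_a)\big(1-(1+K_a)^{-1}K_a^c\big)=1+K_a^t$ therefore bounds $(1+K_a)^{-1}$ on $X_P$, uniformly in $P$.

By (4.11) and (4.1), $K_aK_b\to0$ on $X_P$ if $a\ne b$ and $|P_b-P|\to\infty$. Along a subsequence, at most one $P_a$ stays at bounded distance from $P$. With that factor on the left, $\prod(1+K_a)=1+\sum K_a+o(1)$. So the inverse is uniformly bounded on all $X_P$. Taking $P=x'$ gives (4.9), since finitely many iterations of $K$ remove the local singularity. Local convergence follows by compactness.

For (4.10), let $w=R\phi(\cdot-P_b)$, which is bounded in $X_{P_b}$. Near $P_a$, up to errors $o(d(P_a-P_b)^{-2})$, the terms $K_jw$ with $j\ne a,b$ vanish by (4.11), and $E*\phi(\cdot-P_b)-K_bw$ equals the constant $e=E(P_a-P_b)f_b(\phi)$. So every local limit of $d(P_a-P_b)^2w$ is a bounded field on which $1+K_a$ takes the value $\lim d(P_a-P_b)^2e$. This proves (4.10). ∎

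One of the pairs may be zero. The lemma thus contains the far fields
$$R\phi=Ef(\phi)+o(d^{-2}),\qquad R^*\psi(x)=E(-x)f^*(\psi)+o(d(-x)^{-2}).$$

Suppose now that $\ker L$ is spanned by $w$. Choose $\phi,\psi\in C_0^\infty$ with $\langle w,\psi\rangle=1$ and $\phi$ outside the range of $L$. Then $\tilde L=L+\phi\otimes\psi$ is invertible, $w=\tilde R\phi$, and $w^*=\tilde R^*\psi$ spans the adjoint kernel. Let $f,f^*$ be the far-field vectors of $w,w^*$, and put
$$T=\langle w,w^*\rangle,\qquad \beta=\langle\operatorname{div}(w\otimes w),w^*\rangle .$$
These integrals converge by (4.3). By the resolvent identity, the small eigenvalues are the zeros of
$$1-\langle\tilde R_s\phi,\psi\rangle=s\langle\tilde R_s\phi,w^*\rangle=s(T+o(1)).\tag{4.12}$$

### 4.3 Approximation by bodies

Fix a ball $D$ centered at $0$. An *obstacle* $\mathfrak o$ is either a body $B\subset D$ (with $M=0$) or a bounded field $M\ge0$ supported in $D$ (with $B=\emptyset$). Let $H_{\mathfrak o}$ be the space of solenoidal $H^1$-fields vanishing on $B$, and put $q_{\mathfrak o}(w,\varphi)=\int\nabla w:\nabla\varphi+Mw\cdot\varphi$.

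We write $\mathfrak o_n\to\mathfrak o$ if the following holds whenever $w_n\in H_{\mathfrak o_n}$ converges weakly to $w$ along a subsequence. First, $w\in H_{\mathfrak o}$. Second, for each solenoidal $\varphi\in C_0^\infty(\mathbb R^3\setminus B)$ there are $\varphi_n\in H_{\mathfrak o_n}$, equal to $\varphi$ outside $D$, with
$$\varphi_n\to\varphi\ \text{ in }W^{1,5/3},\qquad q_{\mathfrak o_n}(w_n,\varphi_n)\to q_{\mathfrak o}(w,\varphi).$$

**Lemma 4.2.** *There is $c_0\in(0,1)$ with the following property. Call $M$ admissible if $|M-\mu I|\le c_0\mu$ for some scalar function $\mu\ge0$.*

1. *Every compactly supported admissible $M$ is a limit of finite unions of disjoint balls.*
2. *Every such union is a limit of bodies diffeomorphic to a ball.*
3. *$C^1$-convergence of bodies implies convergence as obstacles.*

*Proof.* (1) We use the correctors of [2]. The Stokes resistance matrix of two unit balls at a large distance $a$ in the direction $k$ is $12\pi\big(I-\frac3{4a}(I+k\otimes k)\big)+O(a^{-2})$; see [10]. It is not scalar. Its rotations therefore generate a convex cone with $I$ in the interior. For small $c_0$ we can thus write $M=\sum_l\alpha_l\mathsf R_l$, with finitely many rotations $\mathsf R_l$ of this matrix and bounded functions $\alpha_l\ge0$.

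Tile space by cubes of side $h$. In each cube place the $l$-th rotated pair, scaled by $\int_{\rm cube}\alpha_l=O(h^3)$. Choose the centers $x_i$ at mutual distances $\gtrsim h$. Let $\zeta_i$ be the decaying Stokes flow equal to $\varphi(x_i)$ on the $i$-th pair, cut off solenoidally at a distance comparable to $h$. Then $-\Delta\zeta_i+\nabla\pi_i=\nu_i-r_i$, where $\nu_i$ is a measure on the surface of the pair, $|r_i|\lesssim1$, and $\int r_i=\int d\nu_i$. Hence $\sum r_i\rightharpoonup M\varphi$ in $L^2$, while $\sum\zeta_i\to0$ in $W^{1,5/3}$.

Let $\varphi_n$ be $\varphi-\sum\zeta_i$, corrected within distance $O(h^3)$ of each pair so as to remove $\varphi-\varphi(x_i)$. This correction tends to zero in $H^1$. Since $w_n$ vanishes on the pairs,
$$q_{\mathfrak o_n}(w_n,\varphi_n)=\int\nabla w_n:\nabla\varphi+\int w_n\cdot\sum r_i+o(1)\to q_M(w,\varphi).$$

(2) Join the balls in a chain by disjoint arcs meeting them normally. Take smooth bodies diffeomorphic to a ball that contain this set and lie in its $1/n$-neighborhood. The set has no cycles, so $\varphi=\operatorname{curl}\Psi$ with a smooth $\Psi$ vanishing near the balls and on the arcs. Put $\varphi_n=\operatorname{curl}(\chi_n\Psi)$, where $\chi_n$ is a logarithmic cut-off rising from $0$ to $1$ between the distances $1/n$ and $n^{-1/2}$ from the arcs. Then $\varphi_n\to\varphi$ in $H^1$.

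(3) Take $\varphi_n=\varphi$. ∎

Let $Y$ have the norm $\sup_xd(x)^{7/4}\|v\|_{L^5(B_1(x))}$, and put $\mathcal Y=C_b(\mathbb R;Y)$. A map has *fading memory* if it commutes with time translations and is continuous for bounded sequences converging locally uniformly in time. By (4.2) and (4.4), $(v,w)\mapsto\mathcal E*\operatorname{div}(v\otimes w)$ is a bounded bilinear map on $\mathcal Y$ with fading memory.

**Lemma 4.3.** *For each obstacle there are $V_{\mathfrak o}\in Y$ and a bounded bilinear map $\mathcal Q_{\mathfrak o}$ on $\mathcal Y$ with fading memory, such that $F_{\mathfrak o}(v)=v-V_{\mathfrak o}+\mathcal Q_{\mathfrak o}(v,v)$ has these properties.*

1. *If $F_B(v)=0$, then $e_1+v$ is a flow past $B$, with bounds depending only on $B$ and $\|v\|_{\mathcal Y}$.*
2. *$(1+\mathcal E*M)F_M(v)=v+\mathcal E*\big(M(e_1+v)+\operatorname{div}(v\otimes v)\big)$.*
3. *If $\mathfrak o_n\to\mathfrak o$, then $V_{\mathfrak o_n}\to V_{\mathfrak o}$ and $\mathcal Q_{\mathfrak o_n}\to\mathcal Q_{\mathfrak o}$ in norm.*

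*Proof.* Let $\mathcal C_k$ be a solenoidal cut-off operator, equal to the identity on $kD$ and supported in $(k+1)D$. Consider first forces $g=g_0+\operatorname{div}g_1$ with $g_0,g_1\in L^{5/2}$ supported in $3D$. For $s\in i\mathbb R\setminus\{0\}$, the Lax–Milgram lemma gives $w=O(s)g\in H_{\mathfrak o}$ with
$$\langle(s+\partial_1)w,\varphi\rangle+q_{\mathfrak o}(w,\varphi)=\langle g,\varphi\rangle\quad(\varphi\in H_{\mathfrak o}),\qquad \|\nabla w\|_2\lesssim\|g\|_{H^{-1}}.$$
Here and in the next two paragraphs, the constants are independent of $\mathfrak o$. Testing with $(1-\mathcal C_3)E_s(x-\cdot)e$ gives
$$w(x)\cdot e=\big\langle w,(s-\partial_1-\Delta)\,\mathcal C_3E_s(x-\cdot)e\big\rangle\qquad(x\notin5D).\tag{4.13}$$

*Low frequencies.* For $|s|\le2$, (4.13) gives $|w|\lesssim d^{-2}\|g\|_{H^{-1}}$ outside $5D$. The adjoint problem has the reflected bound. By the resolvent identity and (4.3), $O(s)$ is Lipschitz in $s$ as a map from $H^{-1}$ to $H^1(6D)$. This also defines $O(0)$. Let $k(t)$ be the time kernel of a smooth low-frequency truncation of $O$. Plancherel's theorem gives $\int(1+t^2)\|k(t)^*\varphi\|^2dt\lesssim\|\varphi\|^2$. So $k$ acts on bounded functions of $t$, and the part $|t|>t_0$ has norm $O(t_0^{-1/2})$.

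*High frequencies.* For $|s|\ge1$, the energy identity gives $\|O(s)\|_{L^2\to L^2}\lesssim|s|^{-1}$, and the bound $|s|^{-1/2}$ from $H^{-1}$ to $L^2$ and from $L^2$ to $H^1$. Since $\partial_sO=-O^2$ and $\|w\|_5\le\|w\|_2^{1/10}\|w\|_6^{9/10}$,
$$\|\partial_s^jO(s)g\|_5\lesssim|s|^{-j-1/20}\|g\|_{H^{-1}}.$$
The piece with $|s|\sim2^l$ therefore has a time kernel of $L^1$-norm $O(2^{-l/20})$.

Thus $O$ maps bounded continuous forces into $C_b(\mathbb R;L^5(6D))$. By (4.13) and (4.4) it maps them into $\mathcal Y$, with fading memory. The factor $s$ in (4.13) is harmless, because $\partial_t\mathcal E=\delta(t)\mathcal E(0+)+(\Delta-\partial_1)\mathcal E$ away from $x=0$.

If $\mathfrak o_n\to\mathfrak o$, the test functions $\varphi_n$ allow passage to the limit even when $g_0,g_1$ converge only weakly in $L^{5/2}$. By Rellich's theorem, $O_n(s)\to O(s)$ in norm as maps into $L^5(6D)$. The uniform bounds above then give norm convergence of the time-dependent operators.

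Split $v\otimes w$ into its parts $F_1$ inside and $F_2$ outside $3D$. The field $a=\mathcal E*\operatorname{div}F_2$ and its time derivative are smooth in $x$ on $2D$. Put
$$\mathcal Q_{\mathfrak o}(v,w)=a-\mathcal C_1a+O\big[\operatorname{div}F_1+(\partial_t+\partial_1-\Delta)\mathcal C_1a\big],\qquad V_{\mathfrak o}=-\mathcal C_1e_1+O(0)(\partial_1-\Delta)\mathcal C_1e_1 .$$
This gives (2) and (3), and a zero of $F_B$ is a weak solution of (1.1). By the dyadic bound, $\mathcal Q_B$ raises the Hölder regularity in time by $1/40$, so $v$ is smooth in $t$. Regularity theory for the steady Stokes system gives smoothness in $x$, and (4.2) improves the decay to $d^{-2}$. ∎

### 4.4 Reformulation

The main theorems will be deduced from the following statement about steady flows.

**Theorem 4.4.** *Let $n\ge2$ and $\eta>0$. There are a Brinkman flow $(M,U)$ and finitely many transversal fields $N_a$ such that $M+\sum t_aN_a$ is compactly supported and admissible for small $t$, and:*

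1. *$L$ has no eigenvalue in $i\mathbb R\setminus\{0\}$.*
2. *The kernels of $L$ and $L^*$ have bases $w_1,\dots,w_n$ and $w_1^*,\dots,w_n^*$ with $\langle w_k,w_j^*\rangle=\delta_{jk}$ and $|w_j^*|+|\nabla w_j^*|\lesssim d(-x)^{-2}$.*
3. *With $w_z=\sum z_kw_k$, one has $|\langle\operatorname{div}(w_z\otimes w_z),w_j^*\rangle+z_j^2|\le\eta|z|^2$.*
4. *The matrices $(\langle N_aw_k,w_j^*\rangle)_{jk}$ span $\mathbb R^{n\times n}$.*

## 5 Proof of main theorems

### 5.1 A degenerate Brinkman flow

We use the following theorem of Vishik [20], in the compactly supported form of Albritton, Brué and Colombo [1].

*There is a smooth, compactly supported plane vortex $\bar v=\Omega_0(|y|)y^\perp$ whose linearized Euler operator has an eigenvalue with positive real part. The eigenfunction has vorticity in $L^2$ and angular wave number at least $2$.*

**Proposition 5.1.** *There are a Brinkman flow $(M,U)$ and a transversal field $N_1$ such that $U$ has no zeros, $\ker L$ is one-dimensional, and $\langle N_1w,w^*\rangle\ne0$. For small $t$, the field $M+tN_1$ is compactly supported and admissible with constant $c_0/2$.*

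*Proof.* Decompose vector fields under rotations about the $x_1$-axis. The *low* part consists of the wave numbers $0,\pm1$, and the *high* part is the rest. The high part of a continuous field vanishes on the axis.

**Step 1: a plane amplifier.** On $L^2_\sigma(\mathbb R^2)$ let $\mathcal Az=\Delta z-a\mathcal P(\bar v\cdot\nabla z+z\cdot\nabla\bar v)$. For an eigenvalue $a\lambda$, the vorticity $\omega$ of $z$ solves
$$\omega+(\lambda+\bar v\cdot\nabla-a^{-1}\Delta)^{-1}(z\cdot\nabla\operatorname{curl}\bar v)=0 .$$
On $L^2((1+|y|^2)dy)$ the map $\omega\mapsto z\cdot\nabla\operatorname{curl}\bar v$ is compact. The resolvent converges strongly as $a\to\infty$ for $\operatorname{Re}\lambda>0$. So the product converges in norm, and the eigenvalues $\lambda$ in this half-plane converge to the inviscid ones.

The low part has no unstable inviscid eigenvalue. This is clear for wave number $0$. For $\pm1$, the regular solution of Rayleigh's equation with wave speed $c$ is the stream function $r(\Omega_0(r)-c)$, whose velocity does not decay if $c\ne0$.

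Fix $a$ large. The operator $\mathcal A$ is sectorial, with discrete spectrum in the right half-plane. Hence there are $\gamma>0$, $J\ge0$ and a sequence $\ell\to\infty$ with
$$\|e^{\tau\mathcal A}\|\lesssim(1+\tau)^Je^{\gamma\tau},\qquad \|e^{\tau\mathcal A}|_{\rm low}\|\lesssim e^{\gamma\tau/2},\qquad \ell^{-J}e^{-\gamma\ell}e^{\ell\mathcal A}\to\mathcal T\ne0\ \text{ in norm}.\tag{5.1}$$

Choose a smooth plane solenoidal field $v(\tau,y)$, compactly supported in $-2<\tau<\ell+2$. It is to equal $a\bar v$ for $0\le\tau\le\ell+1$, and to be a multiple of $\bar v$ for $\tau\ge-1$. Its two end pieces are independent of $\ell$. Let $z$ solve
$$\partial_\tau z-\Delta z+\mathcal P(v\cdot\nabla z+z\cdot\nabla v)=-1_{\tau<-1}\,e_2\cdot\nabla v,\qquad z(-2)=0.\tag{5.2}$$
We can arrange that $\mathcal Tz(0)\ne0$. Indeed, take $v=\delta v^0$ on $(-2,-1)$, and switch on $a\bar v$ quickly just before $\tau=0$. Then $z(0)/\delta$ is close to $-\int e^{-\tau\Delta}e_2\cdot\nabla v^0\,d\tau$, and such fields are dense in $L^2_\sigma$. Fix $b\in C_0^\infty((0,1)\times\mathbb R^2)$ with
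$$\int b\;e_2\cdot e^{\tau\mathcal A}\mathcal Tz(0)\,d\tau\,dy\neq0.\tag{5.3}$$
Let $Z=[-2,\ell+2]\times\{|y|\le r_0\}$, where the disc contains the $y$-supports of $v$ and $b$.

**Step 2: a porous tube.** Define $\varepsilon$ by $e^{\gamma\ell}=\varepsilon^{-3.01}$. We write $\lessapprox$ for an inequality up to a constant times a power of $\ell$. The letter $c$ denotes positive absolute exponents.

Use the variables $x=(\tau/\varepsilon^2,y/\varepsilon)$, and write the velocity as $e_1+\varepsilon V$ and the friction as $\varepsilon^2M$. With $\nabla_\varepsilon=(\varepsilon\partial_\tau,\nabla_y)$ and $E^\varepsilon(\tau,y)=\varepsilon^{-2}E(x)$, the Brinkman equation becomes
$$V+E^\varepsilon*\big(M(\varepsilon^{-1}e_1+V)+\operatorname{div}_\varepsilon(V\otimes V)\big)=0.\tag{5.4}$$
The function $\varrho=\varepsilon d(x)$ satisfies the first two relations in (4.1), and $\varrho\gtrsim1/\varepsilon$ for $\tau\le-\frac14$. We have $|\nabla_\varepsilon^jE^\varepsilon|\lesssim\varrho^{-2-j}$, apart from a singularity at the origin which for $j\le1$ has mass $O(\varepsilon)$. Put $D_j=1+\varrho(\tau-j,y)$ and $D_*=D_{-3\ell}$.

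Take $M=\varepsilon\mu I$ with $\mu=A\mu_0(\tau/\ell,y/\ell^2)$. Here $\mu_0\ge0$ is smooth and radial, equals $1$ on the ball of radius $2$, and vanishes outside the ball of radius $3$. The constant $A$ is fixed in Step 4. With $G^\varepsilon=\varepsilon^{-2}G$, put $\theta=G^\varepsilon*\mu$. Then $\theta\lessapprox D_*^{-2}$ and $|\nabla_y\theta|\lesssim A/\ell$. By (4.5),
$$E^\varepsilon*\operatorname{div}_\varepsilon(\theta e_1\otimes w+w\otimes\theta e_1)=\mathcal Jw+H*(\theta w),\qquad \mathcal Jw:=G^\varepsilon*\operatorname{div}_y(\theta w')\,e_1.\tag{5.5}$$
Note that $\mathcal J^2=0$. The kernel $H$ is $O(\varrho^{-3})$, and by (4.6) its mass on $\{\varrho\sim r\}$ is $O(\varepsilon\log(2r/\varepsilon))$. Hence $|H|*D_*^{-3/2}\lessapprox\varepsilon$.

For $\frac32\le\alpha<3$, the splitting (4.2) gives
$$\varrho^{-3}*(D_*^{-3/2}D_j^{-\alpha})\lesssim D_j^{-\alpha},\qquad |H|*(D_*^{-3/2}D_j^{-\alpha})\lesssim\varepsilon^cD_j^{-\alpha}.$$
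For the second bound, region (i) contributes $\lessapprox\varepsilon D_j^{-\alpha}$, and region (ii) contributes $\lessapprox\min(\varepsilon,D_j^{-\alpha-c})$. Similarly, $\varrho^{-2}*(\varepsilon\mu D_j^{-\alpha})\lessapprox\varepsilon(D_j^{-\alpha}+D_j^{-2})$.

It follows that the derivative of (5.4) at $-\theta e_1$ is $1-\mathcal J+O(\varepsilon^c)$, with inverse $\lessapprox1$, on the fields bounded by any of the weights
$$1,\qquad D_*^{-3/2},\qquad D_j^{-2},\qquad \varpi_j:=D_j^{-2.99}+\varepsilon^{0.99}D_j^{-2}.$$
By (4.6), the residual of $-\theta e_1$ in (5.4) is $\lessapprox\min(\varepsilon,D_*^{-2})\le\varepsilon^{1/4}D_*^{-3/2}$. The contraction principle gives an axisymmetric solution
$$V^0=-\theta e_1+W,\qquad |W|\lessapprox\varepsilon^{1/4}D_*^{-3/2}.$$
Differentiating the equation gives the same bound for $\nabla_yW$.

Let $1+K$ be the derivative of (5.4) at $V^0$, and put $\mathsf G=(1+K)^{-1}E^\varepsilon*$. The inverse is still $\lessapprox1$ for the four weights, and $\|K+\mathcal J\|_{L^\infty\to L^\infty}\lessapprox\varepsilon^{1/4}$.

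**Step 3: upstream influence.** Let $|f|,|F|\le1$ be supported in $Z\cap\{j\le\tau\le j+1\}$, and put $g=\operatorname{div}_\varepsilon F+\varepsilon f$. By Step 2, $|\mathsf Gf|\lessapprox D_j^{-2}$ and $|\mathsf Gg|\lessapprox\varpi_j$. We claim that on $Z\cap\{\tau\le j-1\}$
$$(\mathsf Gf)'=(E^\varepsilon*f)'+O(\varepsilon^{2.2}),\qquad |\mathsf Gg|\lessapprox\varepsilon^{2.99},\qquad |(\mathsf Gg)_{\rm high}|\lesssim\varepsilon^{3.2}.\tag{5.6}$$
The middle bound is immediate. For $w=\mathsf Gf$, write
$$w=E^\varepsilon*f-K(1_{\tau>j-1/4}w)-K(1_{\tau\le j-1/4}w),$$
and evaluate at $\tau\le j-\frac12$. The second term involves the kernel only where $\varrho\gtrsim1/\varepsilon$, and is $\lessapprox\varepsilon^{5/2}$. The transversal part of the third is $\lessapprox\varepsilon^{1/4}\varepsilon^2$, because $\mathcal J$ has no transversal part. This proves the first bound.

Use the same decomposition for $w=\mathsf Gg$. The first two terms are $\lessapprox\varepsilon^3$, with $y$-gradient $\lessapprox\varepsilon^4$. Their high part vanishes on the axis, so it is $\lessapprox\varepsilon^3(\varepsilon|y|)^{1/2}$. Therefore $|w'_{\rm high}|\lessapprox\varepsilon^{3.24}(1+|y|)^{1/2}$ for $\tau\le j-\frac12$. Repeat the decomposition with the cut at $j-\frac12$. Since $\theta(1+|y|)^{1/2}\lessapprox D_*^{-3/2}$, the high part of the term containing $\mathcal J$ is now also $\lessapprox\varepsilon^{3.24}$. This proves (5.6).

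**Step 4: inserting the vortex.** Put $U=\varepsilon^{-1}e_1+V^0+v$. Its residual in the Brinkman equation is
$$r=\partial_\tau v-\Delta_\varepsilon v+v\cdot\nabla v+V^0\cdot\nabla_\varepsilon v+v\cdot\nabla V^0+\varepsilon\mu v .$$
It is supported in $Z$ and bounded by $C+o(1)$, with $C$ independent of $A$. We absorb it by adding to the friction
$$M'=-\frac{r\otimes U+U\otimes r}{|U|^2}+\frac{(r\cdot U)\,U\otimes U}{|U|^4}.$$
Since $|M'|\lesssim\varepsilon|r|$ and $\mu=A$ on $Z$, the result is admissible with constant $c_0/4$ if $A$ is large.

The Green's operator $R$ of this flow is found by solving
$$(1+\mathsf G\mathcal V)w=\mathsf Gf\quad\text{on }Z,\qquad \mathcal Vw:=\operatorname{div}_\varepsilon(v\otimes w+w\otimes v)+M'w .$$
We use the norm
$$\|w\|_*=\sup_Z\big(e^{-\gamma\tau}|w_{\rm high}|+e^{-5\gamma\tau/6}|w_{\rm low}|\big).$$
The operator $\mathcal V$ mixes high and low parts only for $\tau\le-1$, where both weights are of order one.

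In (4.5) we have $\varsigma=|y|^2/(\tau+\sqrt{\tau^2+\varepsilon^2|y|^2})$. So for $\tau\ge\varepsilon^{c}$ and bounded $y$, the kernel $E^\varepsilon$ and its gradient differ by $O(\varepsilon^{1/2})$ from those of $\operatorname{diag}(e^{\tau\Delta},\mathcal Pe^{\tau\Delta})$. On the rest of $Z-Z$, the gradients have mass bounded by a positive power of $\varepsilon$. Together with (5.5), this shows that on $L^\infty(Z)$, in the components $(w',w_1)$,
$$\mathsf G\mathcal V=\begin{pmatrix}\mathcal K'&0\\ *&\mathcal K_1\end{pmatrix}+O(\varepsilon^c),\qquad \|*\|\lessapprox1.\tag{5.7}$$
Here $\mathcal K'$ and $\mathcal K_1$ are the Duhamel operators of the plane Navier–Stokes system linearized at $v$ and of the advection–diffusion equation with velocity $v$.

Formula (5.7) also holds for $\|\cdot\|_*$. To see this, split the source into unit intervals $[j,j+1]$. For $\tau\ge j-1$ the weights cost at most a constant. For $\tau\le j-1$ the Duhamel operators vanish, and (5.6) beats the ratios of the weights, which are at most $C\varepsilon^{-3.01}$ and $C\varepsilon^{-2.51}$.

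By (5.1), parabolic smoothing and the maximum principle, $1+\mathcal K'$ and $1+\mathcal K_1$ have inverses $\lessapprox1$ for $\|\cdot\|_*$. Hence so does $1+\mathsf G\mathcal V$, and $R$ exists.

**Step 5: closing the loop.** Let $\nu$ be the projection of $e_2$ onto $U^\perp$, so that $|\nu-e_2|\lessapprox\varepsilon$. Put $b_\ell=b(\cdot-\ell,\cdot)$ and $N_1=\varepsilon b_\ell\,\nu\otimes\nu$. On bounded scalar functions on $\operatorname{supp}b_\ell$, consider
$$\mathsf Lh=\nu\cdot R(\varepsilon b_\ell h\nu).$$
Let $|h|\le1$. For $\tau\ge\ell-1$, the datum $\mathsf G(\varepsilon b_\ell h\nu)$ is $\lessapprox\varepsilon$, so this part has $\|\cdot\|_*$-norm $O(\varepsilon^{3.5})$. For $\tau\le\ell-1$ it is $\lessapprox\varepsilon^3$. By (5.6) and (4.5), its transversal part there is the uniform cross-flow
$$-\frac{\varepsilon^3}{8\pi}\,e_2\int\frac{b_\ell h}{(\tau'-\tau)^2}\,d\tau'dy'+O(\varepsilon^{3.2}).$$
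A uniform cross-flow is low. It excites the high part only for $\tau<-1$, where it acts as in (5.2). So (5.7) and (5.1) give, uniformly in $h$,
$$\mathsf Lh(\ell+\tau,y)=-\frac{\varepsilon^{-0.01}\ell^{J-2}}{8\pi}\Big[\Big(\int b_\ell h\Big)\,e_2\cdot e^{\tau\mathcal A}\mathcal Tz(0)+o(1)\Big].$$
By (5.3), $\mathsf L$ has an algebraically simple real eigenvalue $\kappa$ with $|\kappa|\to\infty$. Add $-\kappa^{-1}N_1$ to the friction. This preserves $U$ and admissibility, and creates a one-dimensional kernel. Simplicity of $\kappa$ means that $\langle N_1w,w^*\rangle\ne0$. ∎

### 5.2 Generic properties of the kernel

**Proposition 5.2.** *In Proposition 5.1, with some admissibility constant less than $c_0$, one can also arrange that*
$$f'\ne0,\qquad (f^*)'\ne0,\qquad T\ne0,\qquad\beta\ne0,$$
*and that there is no eigenvalue in $i\mathbb R\setminus\{0\}$.*

The idea is that these quantities are analytic in the friction. They can therefore be continued to frictions that are not admissible, where they can be computed.

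*Proof.* **Step 1: the parameter space.** A kernel as in Proposition 5.1 can be restored after a small change of the friction. Indeed, $M+\delta N_1$ has no kernel, so the implicit function theorem gives a nearby velocity field for the changed friction. Let $\Pi$ project onto its orthogonal complement. Adding $t\,\Pi N_1\Pi$, with a suitable $t$ near $-\delta$, restores the kernel.

In this way we add a small multiple of $e^{-|x|^2}I$ to $M$. By (4.12), the required properties are stable under small changes that keep the kernel, so this tail can be cut off again at the end.

Let $\mathscr N$ be the closure of the compactly supported transversal fields in the norm $\sup e^{|x|^2}|N|$. Small elements of $\mathscr N$ preserve admissibility. Consider those $N$ for which $L+N$ has a one-dimensional kernel and the functional $\dot N\mapsto\langle\dot Nw,w^*\rangle$ is nonzero. They form an analytic hypersurface. Let $\mathscr M$ be its component through $0$. On $\mathscr M$ the quantities $f,f^*,T,\beta$ are analytic, up to normalization.

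We need one observation. Let $N$ have compact support, and let $\psi,\psi^*$ be nonzero direct and adjoint eigenfunctions. Then *for a dense set of distant points $p$, there is a unit vector $\nu\perp U(p)$ with $(\nu\cdot\psi)(\nu\cdot\psi^*)\ne0$ at $p$.* Indeed, all fields are analytic outside a ball. If $\psi=hU$ there, then $U\cdot\nabla h=0$, so $\psi$ vanishes far upstream. Solutions of the Stokes system with bounded lower-order coefficients have the unique continuation property [14], so $\psi=0$. The same applies to $\psi^*$.

**Step 2: a probe.** Consider a segment
$$(N,s)=(N_0\pm rN_1,0)\quad\text{or}\quad(N_0,s_0\pm ir),\qquad 0<r\le r_1,$$
along which the Green's operator $R_{N,s}$ exists and has a simple pole $r^{-1}\psi\otimes\psi^*$ at $r=0$. Assume that $c_p=(\nu\cdot\psi)(\nu\cdot\psi^*)(p)>0$. Extend $\nu$ by projecting it onto $U^\perp$. Let $\mathsf K=\nu\cdot R_{N,s}\nu$ act on $L^2(B_\rho(p))$. After rescaling to the unit ball, as $\rho\to0$ and uniformly in $r$,
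$$\rho^{-2}\mathsf K=\mathsf K_0+o(1)+\frac{c_p\rho}r\big(1\otimes1+o(1)\big).\tag{5.8}$$
Here $\mathsf K_0$ comes from the Stokes tensor and has a positive symmetric kernel. By the Perron–Frobenius theorem, $\mathsf K_0+\lambda\,1\otimes1$ has a simple dominant eigenvalue, with a relative gap that is uniform in $\lambda\ge0$.

So $\mathsf K$ has a simple dominant eigenvalue $\kappa(r)$, which is analytic and tends to infinity as $r\to0$. Adding the *probe* $-\kappa(r)^{-1}1_{B_\rho(p)}\nu\otimes\nu$ to $N$ makes $s$ an eigenvalue. On a segment of the first kind with $N_0\in\mathscr M$, this gives a path in $\mathscr M$ starting at $N_0$.

Fix a real reference Green's operator $R_{\rm ref}=R_{\delta N_1,0}$. By the resolvent identity, $R_{N,s}-R_{\rm ref}$ has a continuous kernel. Put $g(N,s)=\nu\cdot(R_{N,s}-R_{\rm ref})(p,p)\nu$. Away from the poles, first-order perturbation theory gives for the dominant eigenvalue
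$$\kappa(N,s)=\kappa_\rho+c_*\rho^3\big(g(N,s)+o(1)\big)\qquad(\rho\to0),\tag{5.9}$$
where $\kappa_\rho\in\mathbb R$ and $c_*>0$ are independent of $(N,s)$.

Let $p\to\infty$ in a cone away from the axis, with $\nu$ converging. By Lemma 4.1, $g(N,s)$ tends to the Oseen memory function (compare [13])
$$g_\infty(s)=\int_0^\infty(e^{-st}-1)\,\nu\cdot\Gamma(t,te_1)\nu\,dt=\text{const}-\frac1{4\pi}\Big(\sqrt{s+\tfrac14}-\int_0^1\lambda^2\sqrt{s+\tfrac{\lambda^2}4}\,d\lambda\Big).$$
The constant is real. We used that $\nu\cdot\Gamma(t,te_1)\nu=(4\pi t)^{-3/2}\big(e^{-t/4}-\int_0^1\lambda^2e^{-\lambda^2t/4}d\lambda\big)$. For $\omega>0$ we have $\operatorname{Im}\sqrt{i\omega+\lambda^2/4}\le\lambda^{-1}\operatorname{Im}\sqrt{i\omega+1/4}$. Hence
$$g_\infty'(0)=-\frac1{8\pi},\qquad \operatorname{Im}g_\infty(i\omega)\ne0\quad(\omega\ne0).\tag{5.10}$$

**Step 3: $f$, $f^*$ and $T$.** Follow the path in $\mathscr M$ to $r=r_1$. As $\rho\to0$, the normalized kernel elements tend to $R_{N,0}(\cdot,p)\nu$ and $R^*_{N,0}(\cdot,p)\nu$. Letting $p\to\infty$, we obtain $f\to\nu$, $f^*\to\nu$ and $T\to-g_\infty'(0)$, with $\nu\perp e_1$. So $f'$, $(f^*)'$ and $T$ are nonzero on an open dense subset of $\mathscr M$.

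**Step 4: $\beta$.** Suppose that $\beta\equiv0$ on $\mathscr M$. By Step 3 and (4.7), we can choose $N_0$ and send $p\to\infty$ so that $\nu\cdot w$ and $\nu\cdot w^*$ have vanishing relative oscillation on $B_1(p)$. Then (5.8) applies with one fixed small $\rho$. After a rotation, $\nu\to e_2$.

By Lemma 4.1, the identity $\beta\equiv0$ passes to the limit. It thus holds in the uniform stream $U=e_1$, for all compactly supported transversal frictions that have a kernel and are close to $N_\rho=-\kappa^{-1}1_{B_\rho}e_2\otimes e_2$. We show that this is false.

For $N_\rho$ we have $w=E*(he_2)$ and $w^*=E(-\cdot)*(h^*e_2)$. Here $h$ and $h^*$ have the form $\rho^{-3}(h_0+O(\rho))(x/\rho)$, and $h_0$ is the Perron eigenfunction of $\mathsf K_0$, with mass one. By Plancherel's theorem, as $\rho\to0$,
$$\langle\partial_1w,w^*\rangle\to(2\pi)^{-3}\int\Big(1-\frac{\xi_2^2}{|\xi|^2}\Big)\frac{2\xi_1^2|\xi|^2}{(\xi_1^2+|\xi|^4)^2}\,d\xi>0 .$$
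The $O(\rho)$ terms contribute $O(\rho|\log\rho|)$ here. So $c_1=\langle\partial_1w,w^*\rangle\ne0$ for our small $\rho$.

Put $q=-(\nabla w^*+\nabla w^{*\top})w$. Since $\langle q,w\rangle=2\beta=0$, there is a solution $\chi$ of $L^*\chi=q$. Its total force $\int(q-N_\rho\chi)$ has first component $c_1$. The third component vanishes by reflection symmetry, and the second can be removed by adding a multiple of $w^*$. Away from the axis, the far fields of $w$, $w^*$ and $\chi$ are therefore $E(x)e_2$, $E(-x)e_2$ and $c_1E(-x)e_1$.

Take a distant point in a direction close to $e_1$, with $y$ parallel to $e_2+e_3$. By (4.7), the transversal parts of the three fields there are nearly parallel to $e_3$, $e_2$ and $e_2+e_3$, respectively. Let $k(x)$ be a unit vector orthogonal to $e_1$ and $w^*(x)$. Add $t\zeta\,k\otimes k$ to the friction, with a small bump function $\zeta\ge0$ at that point. This keeps $w^*$ in the adjoint kernel, and
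$$\frac{d\beta}{dt}\Big|_{t=0}=-\int\zeta\,(k\cdot\chi)(k\cdot w)\neq0 .$$
This is a contradiction.

**Step 5: imaginary eigenvalues.** Work near a small $N\in\mathscr M$ with the properties obtained so far. By (4.12), the nonzero imaginary eigenvalues lie in finitely many small discs. Suppose that every nearby element of $\mathscr M$ has one. On a smaller open subset of $\mathscr M$, the eigenvalues are analytic with constant multiplicities. Shrinking again, we find a small disc on which the following holds:

$(\ast)$ *the eigenvalues in the disc coincide and are purely imaginary.*

This is a set of analytic identities for their power sums.

We first show that $(\ast)$ then holds on an open subset of $\mathscr N$. Follow the path of Step 2 from a compactly supported $N_0$, with $r_1$ small, $p$ distant and $\rho$ small. On the boundary circle of the disc, $\kappa(N,s)$ is not real, by (5.9) and (5.10). The other eigenvalues of $\mathsf K$ there are smaller in modulus than $\kappa(N,0)$. So no eigenvalue crosses the circle along the path, and $(\ast)$ persists up to $r=r_1$.

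By the argument principle, the probe changes the $j$-th power sum by
$$\frac1{2\pi i}\oint s^j\operatorname{tr}\big[(\mathsf K-\kappa(N,0))^{-1}\partial_s\mathsf K\big]ds=\frac1{2\pi i}\oint s^j\,d\log\big(\kappa(N,s)-\kappa(N,0)\big)+O(\rho).$$
Here we used that $\partial_s\mathsf K=-\nu\cdot R_{N,s}^2\nu$ has trace norm $O(\rho^3)$. As $\rho\to0$ and then $p\to\infty$, the last integral tends to $\oint s^jd\log g_\infty=0$. So $(\ast)$ holds for $N_0\pm r_1N_1$ without the probe, for one of the signs. By analyticity in $r_1$ and continuity in $N_0$, it holds on an open subset of $\mathscr N$.

Shrink this set so that the geometric multiplicity is constant, and fix a compactly supported $N_0$ in it, with eigenvalue $s_0$. Differentiating the eigenvalue equation gives
$$\langle\dot N\psi,\psi^*\rangle=-\dot s\,\langle\psi,\psi^*\rangle$$
for all direct and adjoint eigenfunctions. If $s_0$ were multiple, we could choose nonzero $\psi,\psi^*$ with $\langle\psi,\psi^*\rangle=0$, contradicting Step 1. So $s_0$ is simple, and $(\nu\cdot\psi)(\nu\cdot\psi^*)/\langle\psi,\psi^*\rangle$ is purely imaginary.

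Step 2 therefore applies to one of the segments $(N_0,s_0\pm ir)$. By $(\ast)$, a probe of small real strength moves $s_0$ along the imaginary axis, and it does so at nonzero speed. Hence $\kappa(r)$ is real for small $r$, and by analyticity for all $r\le r_1$. Then (5.9) makes $g(N_0,s_0\pm ir_1)$ real. For distant $p$ this contradicts (5.10). ∎

### 5.3 The network

*Proof of Theorem 4.4.* Call the flow of Proposition 5.2 a *unit*, and normalize $w$ so that $\beta=-T$. A unit rotated about the $x_1$-axis is again a unit. Fix a rotated one, called a *relay*, whose far-field vectors $\tilde f,\tilde f^*$ satisfy
$$c:=\tfrac1{4\pi}\tilde f^*\cdot\operatorname{diag}(1,\tfrac12,\tfrac12)f\ne0 .$$
This is possible because $f'$ and $(f^*)'$ are nonzero. Define $c'$ in the same way, with $\tilde f$ in place of $f$. Choose a unit vector $e\perp e_1$ with $f^*\cdot e\ne0$ and $\tilde f\cdot e\ne0$.

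For large $\Lambda$, place $n$ *main* units at the points $\Lambda2^ke$, $1\le k\le n$. In the wake of the $k$-th one, place $2n$ relays at $\Lambda(2^ke+r_le_1)$. The numbers $0<r_1<\dots<r_{2n}$ are chosen below.

**The steady flow.** Add $\delta N_1$ to each copy, so that it has no kernel. The sum of the translated fields $V_a$ solves the equation for the summed friction up to an error $o(1)\sum_ad(\cdot-P_a)^{-2}$, by (4.8) and (4.11). The proof of Lemma 4.1 and the contraction principle give an exact solution $U$ with a correction of the same size.

Let $\Pi$ project onto $U^\perp$, and put $N_a=\Pi N_{1,a}\Pi$. Add $\sum(t_a-\delta)N_a$ to the friction. For $t=o(1)$, the coefficients are those of the original copies up to $o(1)$.

**The reduced matrix.** Let $\tilde R_s$ be the Green's operator of $L+\sum\phi_a\otimes\psi_a$, as in Section 4.2. A small $s$ is an eigenvalue of $L$ exactly when the matrix
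$$S_{ab}(s)=\delta_{ab}-\langle\tilde R_s\phi_b,\psi_a\rangle$$
is singular. Since $\langle N_1w,w^*\rangle\ne0$, the diagonal entries $S_{aa}(0)$ can be used as coordinates in place of $t$. Set them equal to $\alpha_k/\Lambda^2$ for the main units and $\alpha_{kl}/\Lambda$ for the relays.

Multiply the main rows of $S(0)$ by $\Lambda^2$ and the relay rows by $\Lambda$. By (4.10) and (4.7), the result converges. It is holomorphic in $\alpha$, and the estimates allow complex $t$, so the derivatives converge as well. In the limit, the relay rows read
$$\alpha_{kl}x_{kl}=\frac c{r_l}x_k+c'\sum_{i<l}\frac{x_{ki}}{r_l-r_i}.$$
Their solution is $x_{kl}=g_{kl}x_k$ if we choose
$$\alpha_{kl}=\frac{a_l(g_k)}{g_{kl}},\qquad a_l(g):=\frac c{r_l}+c'\sum_{i<l}\frac{g_i}{r_l-r_i},$$
provided all $g_{kl}$ and $a_l(g_k)$ are nonzero. After the relays are eliminated, the entry $(j,k)$ with $j\ne k$ is
$$\text{const}-\sum_lh_{jk}(r_l)g_{kl},\qquad h_{jk}(r):=f^*\cdot E^\circ\big((2^j-2^k)e-re_1\big)\tilde f.\tag{5.11}$$
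The diagonal entries can be adjusted freely by the $\alpha_k$.

For fixed $k$, the $n-1$ functions $h_{jk}$ are linearly independent. Indeed, $h_{jk}$ continues analytically in $r$ up to the point $i|2^j-2^k|$, where $|x|=0$. Its leading term there is a nonzero multiple of $(f^*\cdot x)(\tilde f\cdot x)|x|^{-3}$, which is singular by the choice of $e$. These points are distinct for distinct $j$. For $r_l>0$, the functions remain independent when $1/(r_l-r)$ is adjoined.

For generic $r_l$, two things follow. No nontrivial combination of the $h_{jk}$ vanishes at $n-1$ of the points $r_l$. And for $l>n$, no combination agrees with $1/(r_l-r)$ at $r_1,\dots,r_n$. So (5.11) is a surjective affine function of $g_k$. On its zero set, each $g_{kl}$ is nonconstant, and each $a_l$ is either nonconstant or equal to $c/r_l$. We can therefore choose a zero at which all $g_{kl}$ and $a_l(g_k)$ are nonzero.

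Let $\hat S(s)$ be the Schur complement of the relay block in $S(s)$. We have shown that the limit of $\alpha\mapsto\Lambda^2\hat S(0)$ has a zero at which it is a submersion. For large $\Lambda$ we thus obtain $t$ with $\hat S(0)=0$, at which $t\mapsto\hat S(0)$ is a submersion.

**The kernel.** It is $n$-dimensional, with
$$w_k=\tilde R\Big(\phi_k+\sum_{\text{relays}}O(1)\,\phi_b\Big),\qquad w_j^*=\tilde R^*\Big(\psi_j+\sum_{\text{relays}}O(\Lambda^{-1})\,\psi_b\Big).$$
Since $\partial\hat S_{jk}(0)/\partial t_a=\langle N_aw_k,w_j^*\rangle$, property (4) holds. By (4.9), (4.3) and dominated convergence,
$$\langle w_k,w_j^*\rangle\to T\delta_{jk},\qquad \langle\operatorname{div}(w_z\otimes w_z),w_j^*\rangle\to\beta z_j^2 .$$
Passing to the dual basis gives (2) and (3).

**Other eigenvalues.** By Lemma 4.1, imaginary eigenvalues must tend to $0$ as $\Lambda\to\infty$. For such $s$ we use
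$$S_{ab}(s)-S_{ab}(0)=s\langle\tilde R_s\phi_b,\tilde R^*\psi_a\rangle .$$
By (4.9) and (4.3), there are three cases:

- on the diagonal, this difference is $s(T+o(1))$;
- if $a$ lies in the wake of $b$, the entry is $O(\Lambda^{-1})$ and the difference is $O(|s|\log\Lambda)$;
- otherwise the entry is $O(\Lambda^{-2})$ and the difference is $O(|s|\Lambda^{-1}\log\Lambda)$.

The relay block is triangular up to $O(\Lambda^{-2})$. Its diagonal entries have modulus $\gtrsim\Lambda^{-1}$, because the $\alpha_{kl}$ are real and nonzero. So its inverse is $O(\Lambda)$. No main unit lies in a wake. Inserting these bounds into the Schur complement gives $\hat S(s)=\hat S(s)-\hat S(0)=s(TI+o(1))$, which is invertible for $s\ne0$. This proves (1). ∎

### 5.4 Dynamics

Write $z^2=(z_1^2,\dots,z_n^2)$. The next lemma uses fast variables as in [5, 19].

**Lemma 5.3.** *Let $\Sigma$ and $\eta$ be as in Theorem 2.1. There are $n\geq 2$, a matrix $C$, a hyperbolic set $\Sigma'$ of $\dot z=Cz+z^2$, and an affine map $\mathbb R^n\to\mathbb R^m$ with the following property. Every trajectory in $\Sigma$ is $\eta$-close to the image of a trajectory in $\Sigma'$, after a change of time whose derivative is $\eta$-close to $1$. Periodic trajectories correspond to periodic ones.*

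*Proof.* We use two standard facts. Hyperbolic sets persist in this sense under $C^1$-small perturbations [11]. A compact piece of an attracting slow manifold persists, with $C^1$-close dynamics, when the fast variables are sufficiently fast [6].

Translate $\Sigma$ away from $0$, and approximate the vector field near $\Sigma$ in $C^1$ by a polynomial without constant term. For each monomial $\xi^\alpha$ of degree at least two, up to the degree of the polynomial, introduce a variable obeying
$$\delta\dot\zeta_\alpha=-\zeta_\alpha+\xi_i\zeta_{\alpha-e_i},$$
where $\alpha_i>0$ and $\zeta_{e_j}=\xi_j$. Replace $\xi^\alpha$ by $\zeta_\alpha$ in the equation for $\xi$. For small $\delta$ this realizes $\Sigma$ in a system $\dot\zeta=A\zeta+Q(\zeta)$ on some $\mathbb R^k$, with $Q$ quadratic.

Choose linear forms $l_1,\dots,l_n$ on $\mathbb R^k$ such that the pairs $(l_j,l_j^2)$ form a basis of the space of pairs consisting of a linear and a quadratic form. Put $\iota=(l_1,\dots,l_n)$. There is a linear map $\pi$ with $\pi\iota=I$ and $\pi((\iota\zeta)^2)=Q(\zeta)$. Take $C=\iota A\pi-(I-\iota\pi)/\delta'$. As $\delta'\to0$, the slow manifold is the range of $\iota$, and the slow system is $\dot\zeta=A\zeta+Q(\zeta)$. ∎

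*Proof of Theorem 2.1.* Take $C$ and $\Sigma'$ from Lemma 5.3, and put $\mathcal Z(z)=Cz+z^2$.

**Step 1: perturbations with memory.** Suppose $r[z]$ is a bounded continuous function of time, defined for all curves $z$ near $\Sigma'$ with Lipschitz constant at most $1+\max_{\Sigma'}|\mathcal Z|$. Suppose that $r$ has fading memory and is uniformly small. We claim that every trajectory $\zeta$ in $\Sigma'$ is traced by a solution of
$$\dot z=\mathcal Z(z)+r[z].\tag{5.12}$$
Seek $z(t(\sigma))=\zeta(\sigma)+h(\sigma)$ with $t(\sigma)=\int_0^\sigma(1+\vartheta)$. The equation becomes
$$h'-D\mathcal Z(\zeta)h-\vartheta\mathcal Z(\zeta)=(1+\vartheta)\big(\mathcal Z(\zeta+h)-\mathcal Z(\zeta)+r[z]\circ t\big)-D\mathcal Z(\zeta)h .$$
The operator on the left has a right inverse from $L^\infty$ to $W^{1,\infty}\times L^\infty$, bounded uniformly in $\zeta$. To obtain it, integrate the stable component forward and the unstable component backward, and let $\vartheta$ absorb the component along $\mathcal Z$.

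The right side is $O(|h|^2+|\vartheta||h|+|r|)$, so a small ball is mapped into itself. This ball is compact, and the map is continuous, for locally uniform convergence of $h$ and weak-$*$ convergence of $\vartheta$. The Schauder–Tychonoff theorem gives a solution. If $\zeta$ is periodic, we use periodic pairs $(h,\vartheta)$ and obtain a periodic $z$.

**Step 2: the linear problem.** Take the flow of Theorem 4.4, with a small error in (3). Choose $N=\sum t_aN_a$ with $\langle Nw_k,w_j^*\rangle=-C_{jk}$, and put $M_\varepsilon=M+\varepsilon N$. Choose $\phi_k\in C_0^\infty$ with $\langle\phi_k,w_j^*\rangle=\delta_{jk}$, and put
$$L^\sharp=L+\sum\phi_j\otimes w_j^* .$$
If $(s+L^\sharp)w=0$, then $(s+1)\langle w,w_j^*\rangle=0$. So, by (1) and (2), $L^\sharp$ has no eigenvalue on $i\mathbb R$. Also $L^\sharp w_k=\phi_k$.

Let $\mathfrak W$ be the closure, in the operator norm on $\mathcal Y$, of the time convolutions with kernels in $L^1(\mathbb R;\mathcal L(Y))$. The operator $\mathcal K=\mathcal E*(L^\sharp-\partial_1+\Delta)$ belongs to $\mathfrak W$. To see this, truncate $V$ in space, and use $\int_{t_0}^\infty|\mathcal E|\,dt\lesssim t_0^{-1/8}d^{-7/4}$ and the same bound for $\nabla\mathcal E$.

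The usual proof of Wiener's lemma applies in $\mathfrak W$. On a narrow frequency band, an element is close in norm to the value of its symbol, and at high frequencies it is small. Neumann series and a finite partition of unity therefore give $(1+\mathcal K)^{-1}\in1+\mathfrak W$. In the same way $1+\mathcal E*M_\varepsilon$ is invertible, since $M_\varepsilon\ge0$.

Put $\mathcal R=(1+\mathcal K)^{-1}\mathcal E*$. For the forces $g$ used below,
$$\Big(\frac d{dt}+1\Big)\langle\mathcal Rg,w_j^*\rangle=\langle g,w_j^*\rangle.\tag{5.13}$$
This is the equation tested with $w_j^*$. The test is justified by truncating the total force and using (4.3).

**Step 3: reduction.** For a body $B$ and $v\in\mathcal Y$, put
$$g(v)=-\varepsilon Nv-\operatorname{div}(v\otimes v),\qquad b(v)=(1+\mathcal K)^{-1}(1+\mathcal E*M_\varepsilon)(F_{M_\varepsilon}-F_B)(V+v).$$
Fix a small $\varepsilon$. By Lemmas 4.2 and 4.3, there is a body $B$ diffeomorphic to a ball for which $b$ and its Lipschitz constant are less than $\varepsilon^3$ on the unit ball of $\mathcal Y$. This remains true for all bodies $C^1$-close to $B$.

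Given a curve $z$ as in Step 1, put $x_j(t)=\varepsilon z_j(\varepsilon t)$. By the contraction principle, solve
$$v=\mathcal R\Big[\sum_j\big(x_j+\langle b(v),w_j^*\rangle\big)\phi_j+g(v)\Big]+b(v).\tag{5.14}$$
The map $z\mapsto v$ has fading memory. On slowly varying functions, an element of $\mathfrak W$ acts as its symbol at $0$, up to $o(1)$. Hence $v=\sum x_kw_k+o(\varepsilon)$ in $\mathcal Y$, uniformly in $z$. By property (3), the equation
$$\dot x_j=\langle g(v)+b(v),w_j^*\rangle\tag{5.15}$$
therefore has the form (5.12) in the slow time $\varepsilon t$, with $r$ as small as we wish. Step 1 provides a solution for each trajectory in $\Sigma'$.

By (5.13)–(5.15), the bounded function $\langle v-b(v),w_j^*\rangle-x_j$ is annihilated by $d/dt+1$, so it vanishes. Apply $1+\mathcal K$ to (5.14). The terms containing $\phi_j$ cancel, and Lemma 4.3(2) leaves
$$(1+\mathcal E*M_\varepsilon)F_B(V+v)=0 .$$
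Hence $u=U+v$ is a flow past $B$. It is time-periodic if $z$ is periodic.

Finally, $\varepsilon^{-1}\langle u(t)-U,w_j^*\rangle=z_j(\varepsilon t)+O(\varepsilon^2)$. Since $\|u-U\|_{\mathcal Y}\lesssim\varepsilon$, (4.3) allows us to replace $w_j^*$ by a test function with an arbitrarily small error. Composing with the affine map of Lemma 5.3 gives $\mathcal O$. ∎

*Proof of Theorem 2.2.* Apply Theorem 2.1 to the suspension of Smale's horseshoe, whose trajectories are coded by the sequences in $\{0,1\}^{\mathbb Z}$. For small $\eta$, the signal $\mathcal O(u(t))$ determines the sequence, even if the signal is known only up to an error $\eta$. Each symbol takes a time at most $C/\varepsilon$.

Periodic sequences that are not shifts of one another therefore give non-stationary periodic flows that are not time translates of one another. This proves (1).

By the uniform bounds, the closure of the set of all constructed flows and their translates is a compact set of flows. For each $k$ it contains $2^k$ flows whose signals are $\eta$-separated on the interval $[0,Ck/\varepsilon]$. Its topological entropy is thus at least $(\varepsilon/C)\log2$. ∎
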